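\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbf k}
\newcommand{\vel}{\mathbf c}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Disc}{\mathcal D}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Var}{\mathcal V}
\newcommand{\ee}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Global solutions for the Camassa--Choi equation at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the infinite depth Camassa--Choi equation, the KP-II analogue of the Benjamin--Ono equation, on $\R^2$. For all initial data that are small in the scale-invariant space $\dot H^{\frac14,0}$ we prove that a global solution exists, that regular data remain regular for all time, and that the solution scatters under a mild low frequency condition. No spatial localization or transverse regularity is assumed, and no other norm needs to be small.
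\end{abstract}

\maketitle

\section{Introduction}

This article concerns real-valued solutions of the infinite depth Camassa--Choi equation \cite{CC},
\begin{equation}\label{CC}
\left(u_t+\mathcal H^{-1}u_{xx}-uu_x\right)_x+u_{yy}=0,\qquad u(0)=u_0,
\end{equation}
where $(x,y)\in\R^2$ and $\mathcal H^{-1}$ has symbol $i\sgn\xi$. It models internal waves in deep water that vary slowly in the transverse direction. Our aim is to prove global existence under a smallness condition that respects the symmetries of the equation.

Besides translations, these symmetries are the scaling and the Galilean shifts
\begin{equation}\label{Sym}
u\mapsto\lambda u(\lambda^2t,\lambda x,\lambda^{\frac32}y),\qquad u\mapsto u(t,x+cy-c^2t,y-2ct).
\end{equation}
Write $\|f\|_{\dot H^{s,0}}=\||D_x|^sf\|_{L^2}$ and $\|f\|_{H^{s,0}}=\|\la D_x\ra^sf\|_{L^2}$. The invariant Sobolev space is $\dot H^{\frac14,0}$. No known conservation law controls it: the mass is supercritical and the energy is indefinite.

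For the KP-II equation, Hadac--Herr--Koch \cite{HHK} proved global well-posedness and scattering for small data in the corresponding invariant space $\dot H^{-\frac12,0}$. Their proof is by iteration, which also gives local solutions for the dispersion $|D_x|^\alpha\partial_x$ when $\alpha>\frac43$ \cite{Hadac}; see \cite{HST} for the problem on the cylinder. Equation \eqref{CC} is the case $\alpha=1$, and it is quasilinear. Linares--Pilod--Saut \cite{LPS} showed that its flow is not $C^2$ on any anisotropic Sobolev space, and proved local well-posedness when $u_0\in H^{s,0}$, $s>\frac74$, and $\partial_x^{-1}\partial_yu_0\in L^2$.

Global solutions were first constructed by Harrop-Griffiths--Marzuola \cite{HGM}. They proved global existence, decay and scattering when
\[
\|u_0\|_{H^{4,0}}+\|y^2\partial_xu_0\|_{L^2}+\|(x\partial_x+y\partial_y)u_0\|_{L^2}\ll1,
\]
together with a finite depth analogue. They also identified $\dot H^{\frac14,0}$ as the natural space for the problem and showed that iteration fails there. For data without localization, Ifrim--Tataru \cite{IT2} conjectured that small solutions of cubic quasilinear dispersive equations in two dimensions are global. This is proved for Schr\"odinger flows in \cite{IT2,IPT}, with smallness imposed more than half a derivative above scaling.

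For $\K=(\xi,\eta)$ we set $v=\eta/\xi$, and we write \eqref{CC} as
\[
\Lin u=uu_x,\qquad \Lin=\partial_t-i\omega(D),\qquad\omega(\K)=\xi|\xi|-\xi^{-1}\eta^2.
\]
The linear propagator is $S(t)=e^{it\omega(D)}$ and the group velocity is
\[
\vel(\K)=-\nabla\omega(\K)=(-2|\xi|-v^2,\,2v).
\]

Our main result requires smallness of the invariant norm only:

\begin{thm}\label{thm:Main}
There exists $\epsilon_0>0$ such that every real $u_0\in\dot H^{\frac14,0}$ with
\begin{equation}\label{Small}
\|u_0\|_{\dot H^{\frac14,0}}\le\epsilon_0
\end{equation}
generates a global distributional solution $u\in C(\R;\dot H^{\frac14,0})$ of \eqref{CC} with the following properties.
\begin{enumerate}
\item If $u_0\in\dot H^{s,0}$ with $-\frac1{10}\le s\le4$, then $u\in C(\R;\dot H^{s,0})$ and
\begin{equation}\label{Uniform}
\sup_{t\in\R}\|u(t)\|_{\dot H^{s,0}}\lesssim\|u_0\|_{\dot H^{s,0}}.
\end{equation}
\item If $u_0\in H^{k,0}$ for an integer $k\ge3$, then $u\in C(\R;H^{k,0})$. It is the only such solution with $u,u_x\in L^4_{\mathrm{loc}}(\R;L^\infty)$, and on bounded time intervals it depends continuously on $u_0\in H^{k,0}$.
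\end{enumerate}
\end{thm}

A low frequency condition, again without smallness, gives scattering:

\begin{thm}\label{thm:Scat}
If in addition $u_0\in\dot H^{-\frac1{10},0}$, then the limits $\lim_{t\to\pm\infty}S(-t)u(t)$ exist in $\dot H^{s,0}$ for each $s\in[-\frac1{10},4]$ such that $u_0\in\dot H^{s,0}$.
\end{thm}

\begin{rem}
Both theorems apply to every Schwartz function satisfying \eqref{Small}, however large its mass, amplitude or slope. By scaling, global regularity for smooth data that are small in $\dot H^{s,0}$ for a single $s\ne\frac14$ would be equivalent to global regularity for all smooth data. We expect that Theorem~\ref{thm:Scat} needs some low frequency hypothesis, since for KP-II there are small smooth $L^2$ data that do not scatter \cite{Chen}.
\end{rem}

\begin{rem}
Like Tao's theorem on wave maps \cite{Tao}, Theorem~\ref{thm:Main} is a global regularity theorem under a critical smallness condition. For data rougher than $H^{3,0}$ the solution is a limit of smooth solutions along a subsequence, and we do not prove that it is unique. We do not treat the finite depth equation.
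\end{rem}

We now describe the proof. Rescale so that the wave under study has frequency $1$. The part of $u$ at frequency $\nu\ll1$ may then have $L^2$ norm $\epsilon_0\nu^{-\frac14}$, and it can shift the phase of the wave by a comparable, unbounded amount. We therefore do not compare $u$ with linear solutions, and the proof of Theorem~\ref{thm:Main} does not use the $L^4_{t,x,y}$ norm of $u$, the usual tool for cubic terms in two dimensions. Instead we follow the transport of mass in each frequency cell. This gives bilinear $L^2$ estimates without loss for separated frequencies. For frequencies at a small distance $\lambda$ the squared bilinear estimate loses a factor $\lambda^{-\frac34}$. The key point is that any loss $\lambda^{-a}$ with $a<1$ still controls all quartic terms except the self-interaction of a single wave. That term is given by a real potential, so it moves no mass.

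We combine normal forms \cite{Shatah} with interaction Morawetz estimates \cite{CKSTT,PV}, following the strategy of Ifrim--Tataru \cite{IT1,IT2} and Ifrim--Pineau--Tataru \cite{IPT}. From those works we take the use of corrected densities, of bilinear norms that are uniform under translation, and of the reality of the diagonal cubic symbol. Keeping the low frequency transport term out of the normal form follows \cite{ITBO}. The frequency cells are those of Koch--Li \cite{KL}, as adapted to \eqref{CC} in \cite[Appendix A]{HGM}.

Section~\ref{sect:Prelim} fixes notation and Section~\ref{sect:Bil} develops the bilinear estimates. In Section~\ref{sect:AP} we prove local well-posedness and state the main energy estimate, whose proof occupies Sections~\ref{sect:NF} and~\ref{sect:Close}. The two theorems are proved in Section~\ref{sect:Global}.

\section{Preliminaries}\label{sect:Prelim}

The symmetry $u\mapsto u(-t,-x,y)$ lets us work on $I=[0,T]$. We write $z=(x,y)$ and $f^h(t,z)=f(t,z-h)$. The norm of $L^p(I\times\R^2)$ is $\|\cdot\|_p$, and $L^pL^q=L^p_t(I;L^q_z)$. Two absolute constants, $\delta\ll1$ and $K\gg1$, both powers of two, are fixed in Lemma~\ref{lem:Member} and Section~\ref{sect:Y}. Implicit constants may depend on them, but never on $T$.

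\subsection{The resonance function}
For $\K_0=\K_1+\K_2$ let $\Omega=\omega(\K_0)-\omega(\K_1)-\omega(\K_2)$. Then
\begin{equation}\label{Res}
\Omega=\xi_0\xi_1\xi_2\left(\frac2{\max_j|\xi_j|}+\frac{(v_1-v_2)^2}{\xi_0^2}\right),\qquad
\frac{v_1-v_2}{\xi_0}=\frac{v_1-v_0}{\xi_2}=\frac{v_0-v_2}{\xi_1}.
\end{equation}
If the bilinear multipliers $\mathcal T$ and $\mathcal B$ have symbols $im$ and $m/\Omega$, then
\begin{equation}\label{NF}
\Lin\mathcal B(f,g)=-\mathcal T(f,g)+\mathcal B(\Lin f,g)+\mathcal B(f,\Lin g).
\end{equation}
We call $\mathcal B$ the \emph{normal form} of $\mathcal T$. The normal form of $\frac12\partial_x(fg)$ is denoted by $B$.

\subsection{Frequency cells}
Fix an even $0\le\varphi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Given a sign, a level $N_Q\in2^{\delta\Z}$ and a slope $v_Q\in\delta N_Q^{1/2}\Z$, the \emph{cell} $Q$ is the support of
\[
\varphi_Q(\K)=1_{\pm\xi>0}\,\varphi\Big(\frac{\log_2(|\xi|/N_Q)}\delta\Big)\,\varphi\Big(\frac{v-v_Q}{\delta N_Q^{1/2}}\Big).
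\]
We put $u_Q=\varphi_Q(D)u$, so that $u_{-Q}=\bar u_Q$. For a nonnegative sequence $e=(e_Q)$ let
\[
e(N)^2=\sum_{N_Q=N}e_Q^2,\qquad\|e\|_{\ell^2_s}^2=\sum_NN^{2s}e(N)^2.
\]

To \emph{normalize at $Q$} means to apply \eqref{Sym} so that $N_Q=1$ and $v_Q=0$. Then $Q$ or $-Q$ lies within $3\delta$ of $\K_*=(1,0)$. The other cells keep their form, with shifted lattices of slopes. Sequences indexed by cells always transform like $\|u_Q\|_{L^2}$. In normalized coordinates, $\Disc_j$ is the disc of radius $j/100$ about $\K_*$.

For two cells with $N_{Q'}\le N_Q$ we define the symmetric quantities
\[
W_{QQ'}=N_Q+N_{Q'}+(v_Q-v_{Q'})^2,\qquad\beta_{QQ'}=N_{Q'}^{\frac34}W_{QQ'}^{-\frac12},\qquad d_{QQ'}=W_{QQ'}/N_{Q'}.
\]
The cells are \emph{close}, whatever their signs, if $N_Q\le(1+10^{-4})N_{Q'}$ and $|v_Q-v_{Q'}|\le10^{-4}N_{Q'}^{1/2}$. For cells $Q_j$ we abbreviate $u_j=u_{Q_j}$, $\beta_{jl}=\beta_{Q_jQ_l}$, and so on. Normalizing at $Q_1$ and using $W_{23}\lesssim W_{12}+W_{13}$ gives
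\begin{equation}\label{Triangle}
d_{23}\lesssim d_{12}d_{13},\qquad\beta_{12}\beta_{13}\lesssim\beta_{11}\beta_{23}.
\end{equation}
By the Cauchy--Schwarz inequality, when $N_{Q'}=1$,
\begin{equation}\label{Sum}
\sum_{N_Q=N}\beta_{Q'Q}e_Q\lesssim\min\{N^{\frac12},N^{-\frac12}\}\,e(N),\qquad\sum_Qd_{Q'Q}^{\frac18}\beta_{Q'Q}e_Q\lesssim\|e\|_{\ell^2_{1/4}}.
\end{equation}
The second bound is invariant, so it holds for every $Q'$. Grouping the slopes into intervals of length $\max\{1,N\}^{1/2}$ and applying Young's inequality with the kernel $\la j\ra^{-1}\in\ell^{4/3}$, we also obtain
\begin{equation}\label{Sum4}
\Big\|\sum_{N_Q=N}\beta_{Q'Q}e_Q\Big\|_{\ell^4(\{Q':N_{Q'}=1\})}\lesssim\min\{N^{\frac12},N^{-\frac38}\}\,e(N).
\end{equation}

\subsection{Small scales}
For $\nu\in2^\Z$, $P_\nu$ is a Littlewood--Paley projection to $\frac\nu2\le|\K|\le2\nu$. For $\lambda\in2^\Z$ and $\K_q\in\lambda\Z^2$, the \emph{$\lambda$-square} $q$ is the support of $\chi_q=(\varphi\otimes\varphi)((\K-\K_q)/\lambda)$, and $f_q=\chi_q(D)f$. We write $q\sim q'$ if $K\lambda\le|\K_q-\K_{q'}|\le100K\lambda$.

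Let $w=\la z\ra^{-10}$, $w_\nu=\nu^2w(\nu\,\cdot)$ and $M_\nu f=(w_\nu*|f|^2)^{1/2}$. For a Schwartz function $\kappa$, Bessel's inequality on squares of side $2\pi/\lambda$ gives
\begin{equation}\label{Bessel}
\sum_q\Big|\int e^{i\K_q\cdot h}\lambda^2\kappa(\lambda h)F(h)\,dh\Big|^2\lesssim\int w_\lambda|F|^2\,dh.
\end{equation}
Moreover, $w_\lambda$ is comparable to a weight with Fourier support in $|\K|\le\lambda$. Hence
\begin{equation}\label{Square}
|f_q|\lesssim M_\lambda f_q,\qquad\sum_q|f_q|^2\lesssim(M_\lambda f)^2\lesssim\sum_q(M_\lambda f_q)^2.
\end{equation}
We measure products by
\[
[f,g]=\sup_h\|f^hg\|_2,\qquad[f,g]_*=\sup_{h,\ 0<\nu\le1}\nu^{-\frac12}\|f^hM_\nu g\|_2.
\]
Both are symmetric, and are translation-invariant seminorms in each argument. Young's inequality and \eqref{Square} give
\begin{equation}\label{Star}
[f,g]_*^2\lesssim\int_I\|f\|_{L^4}^2\|g\|_{L^2}^2\,dt,\qquad[f,g_q]^2\lesssim\lambda[f,g_q]_*^2\quad(\lambda\le1).
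\end{equation}

\subsection{Multilinear Fourier multipliers}
As in \cite{Tao}, $L(f_1,\dots,f_n)$ denotes any expression $\int f_1^{h_1}\cdots f_n^{h_n}\,d\mu(h)$, where $\mu$ is a time-independent measure of mass $O(1)$. A multiplier has this form if, after a linear change of variables, its symbol is supported in a unit ball and is bounded in a Sobolev space of order greater than half the dimension. Products of such symbols again have this form.

We will use the following example. For $|\K_1|\le\frac12$ and $\K_2\in\Disc_7$,
\begin{equation}\label{LowHigh}
\frac1\Omega=\frac{\xi_1}{\xi_0\xi_2}\left(\frac{2\xi_1^2}{\xi_2+\max\{\xi_1,0\}}+\frac{(\eta_1-v_2\xi_1)^2}{\xi_0^2}\right)^{-1}.
\end{equation}
On $|\K_1|\sim\nu$ the function $\nu/\Omega$ is bounded in $W^{3,\infty}$ in the four variables $(\K_1/\nu,\K_2)$. So $1/\Omega$ acts there as $\nu^{-1}L$.

Finally, if $\hat f,\hat g$ are supported in $\Disc_5$, then
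\begin{equation}\label{Flux}
\partial_t(f\bar g)+\nabla\cdot J(f,g)=\Lin f\,\bar g+f\,\overline{\Lin g},
\end{equation}
where the sesquilinear form $J$ has symbol $\int_0^1\vel(\K'+\theta(\K-\K'))\,d\theta$. For real $b$ we set $T_b=b\partial_x+\frac12b_x$, so that $2\Re(\bar fT_bf)=\partial_x(b|f|^2)$.

\section{Bilinear estimates}\label{sect:Bil}

\subsection{Separated frequencies}
Our first norm records only that the mass of a function travels at approximately the group velocity of a given cell.

\begin{defn}
Normalize at $Q$ and let $\vel_*=\vel(\K_*)=(-2,0)$. Then $\|f\|_{X_Q}^2$ is the infimum of the total variation of the measure $\partial_t\rho+\nabla\cdot J$ on $\R^3$, over all $\rho,J\in L^1(\R^3)$ such that
\[
\rho\ge0,\qquad|J-\vel_*\rho|\le10^{-6}\rho,\qquad1_I|f|^2\le w*\rho.
\]
In other coordinates the norm transforms like the $L^2$ norm.
\end{defn}

This norm is monotone in $|f|$, is translation invariant, and satisfies Minkowski's integral inequality. Its square is subadditive in the time interval. In normalized coordinates it controls the $L^\infty L^2$ and $L^\infty L^\infty$ norms.

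\begin{lem}\label{lem:Member}
Normalize at $Q$. If $\hat f$ is supported in $|\K-\K_*|\le\frac34$, then
\begin{equation}\label{Member1}
\|f\|_{X_Q}^2\lesssim\|f(0)\|_{L^2}^2+\|f\|_2^2+\|f\,\Lin f\|_1.
\end{equation}
If $\hat f$ is supported in $|\K-\K_*|\le5\delta$ and $b$ is real with $|b|\le\delta$, then
\begin{equation}\label{Member2}
\|f\|_{X_Q}^2\lesssim\|f(0)\|_{L^2}^2+\|\Re(\bar f(\Lin f-T_bf))\|_1.
\end{equation}
\end{lem}

\begin{proof}
In both cases the right side bounds $\|f(T)\|_{L^2}^2$, which accounts for the jumps at the ends of $I$. Also $|f|^2\lesssim w*|f|^2$. For \eqref{Member1} take $\rho=C1_I|f|^2$ and $J=\vel_*\rho$. For \eqref{Member2} take a constant multiple of
\[
\rho=1_I\,w_\delta*|f|^2,\qquad J=1_I\,w_\delta*\big(J(f,f)-(b|f|^2,0)\big).
\]
The Fourier support of $f$ gives $|J(f,f)-\vel_*|f|^2|\le C\delta\,w_\delta*|f|^2$, and $w_\delta*w_\delta\le Cw_\delta$, with $C$ independent of $\delta$. Hence $|J-\vel_*\rho|\le C\delta\rho$. We fix $\delta\le10^{-6}$ so that $C\delta\le10^{-6}$.
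\end{proof}

We will use the interaction Morawetz identity in the following form; compare \cite{PV,IT1} and the div-curl lemma of \cite{WZ}. Suppose that $\partial_t\rho_j+\nabla\cdot J_j=g_j$ for $j=1,2$. Given a unit vector $n$ and $s_0\in\R$, let
\[
(\rho_1,\rho_2)=\iint_{n\cdot(z_1-z_2)>s_0}\rho_1(z_1)\rho_2(z_2)\,dz_1dz_2.
\]
Let $\tilde\rho_1,\tilde J_1$ be the integrals of $\rho_1$ and $n\cdot J_1$ over the line $n\cdot z=s+s_0$. Define $\tilde\rho_2,\tilde J_2$ in the same way on the line $n\cdot z=s$. Then
\begin{equation}\label{Morawetz}
\frac d{dt}(\rho_1,\rho_2)=\int\big(\tilde J_1\tilde\rho_2-\tilde\rho_1\tilde J_2\big)\,ds+(g_1,\rho_2)+(\rho_1,g_2).
\end{equation}

\begin{lem}\label{lem:Bil}
If $Q,Q'$ are not close, then
\[
[f,f']\lesssim\beta_{QQ'}\|f\|_{X_Q}\|f'\|_{X_{Q'}}.
\]
In coordinates normalized at any cell $Q_0$ we also have $[f,f']_*\lesssim(d_{Q_0Q}d_{Q_0Q'})^C\|f\|_{X_Q}\|f'\|_{X_{Q'}}$.
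\end{lem}

\begin{proof}
Assume $N_{Q'}\le N_Q$, normalize at $Q'$, and write $N=N_Q$, $v=v_Q$. Choose $(\rho,J)$ and $(\rho',J')$ as in the definition. The velocity $J'/\rho'$ is within $10^{-6}$ of $(-2,0)$, while
\[
J/\rho=(Nc_1-vN^{\frac12}c_2-v^2,\ 2v+N^{\frac12}c_2)\quad\text{with}\quad|(c_1,c_2)-(-2,0)|\le10^{-6}.
\]
If $2(N-1)+v^2\ge2\cdot10^{-4}$, the ranges of the first components are separated by $\gtrsim W_{QQ'}$. Otherwise $W_{QQ'}\sim1$ and $|v|>10^{-4}$, and the ranges of the second components are separated by $\gtrsim1$. So for $n$ along one of the axes, \eqref{Morawetz}, justified by mollification, gives
\[
\sup_{s_0}\iint\tilde\rho\,\tilde\rho'\,ds\,dt\lesssim W_{QQ'}^{-1}\|f\|_{X_Q}^2\|f'\|_{X_{Q'}}^2.
\]
Now $|f|^2\le L(\rho)$, $|f'|^2\le w*\rho'$ and $w_\nu(z)\le\nu\cdot\nu\la\nu\,n\cdot z\ra^{-10}$. Hence $[f,f']^2$ and $[f,f']_*^2$ obey the same bound. The estimate for $[f,f']$ is invariant under \eqref{Sym}. Normalizing at $Q_0$ instead changes $w_\nu$ and all norms by at most a power of $d_{Q_0Q'}$.
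\end{proof}

\subsection{Nearby frequencies}
In coordinates normalized at $Q$ we define
\[
\|u\|_{Y_Q}^4=\sup_\lambda\ \lambda^{\frac74}\sum_{q\sim q',\ \K_q,\K_{q'}\in\Disc_1}[u_q,u_{q'}]_*^2.
\]
This quantity also transforms like the $L^2$ norm. For linear solutions the natural power would be $\lambda^1$. The next lemma is our substitute for the $L^4$ estimate. Its proof uses a Whitney decomposition, as in \cite{TVV}.

\begin{lem}\label{lem:Near}
Normalize at $Q$, let $u\in L^\infty L^2$ and put $Y=\|u\|_{Y_Q}$. Let $f=L(u)$ have Fourier support in $\Disc_{1/2}$. Then for all $g,\nu,h,h'$,
\begin{gather}
\|f\|_{L^4L^8}\lesssim Y,\label{L48}\\
\|f^3g\|_1\lesssim Y^2[f,g]_*,\label{Triple}\\
\||f^{h'}|^2P_\nu(f\bar f^h)\|_1+\|P_\nu(f\bar f^h)\|_2^2\lesssim\nu^{-\frac34}Y^4.\label{Mean}
\end{gather}
\end{lem}

\begin{proof}
For every $\lambda$ we have $\sum_{q\sim q'}[f_q,f_{q'}]_*^2\lesssim\lambda^{-\frac74}Y^4$. Let $p_\mu$ be the kernel of $P_\mu$ and set
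\[
\Pi_\mu f(z)=\int p_\mu(h)f(z-h)f(z+h)\,dh.
\]
This is the part of $f^2$ in which the two frequencies differ by about $\mu$. Thus $f^2=\sum_{\mu\le1}\Pi_\mu f$ and $|\Pi_\mu f|\lesssim(M_\mu f)^2$.

Decompose $f$ into $\frac\mu{16K}$-squares. Only pairs $r\sim r'$ contribute to $\Pi_\mu f$, and their contributions have boundedly overlapping Fourier supports. The same holds with $f_q$ in place of $f$, for a $\lambda$-square $q$ and $\mu\lesssim\lambda$. By \eqref{Star},
\begin{equation}\label{Pi}
\|\Pi_\mu f\|_2^2+\sum_q\|\Pi_\mu f_q\|_2^2\lesssim\mu^{-\frac34}Y^4.
\end{equation}

\emph{Proof of \eqref{L48}.} At each time $\|\Pi_\mu f\|_{L^\infty}\lesssim\mu^{\frac12}\|f\|_{L^8}^2$. Interpolation with \eqref{Pi} gives $\|\Pi_\mu f\|_{L^2L^4}\lesssim\mu^{\frac1{16}}Y\|f\|_{L^4L^8}$. Sum in $\mu$ and divide by the finite quantity $\|f\|_{L^4L^8}$.

\emph{Proof of \eqref{Triple}.} H\"older's inequality in $\mu$ gives
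\[
|f_q|^3\lesssim\sum_{\mu\lesssim\lambda}(\lambda/\mu)^{\frac1{16}}|\Pi_\mu f_q|^{\frac32}\lesssim\sum_{\mu\lesssim\lambda}(\lambda/\mu)^{\frac1{16}}|\Pi_\mu f_q|\,M_\mu f_q.
\]
Therefore $\|f_q^3g\|_1\lesssim c_q[f_q,g]_*$, where $c_q=\sum_\mu(\lambda/\mu)^{\frac1{16}}\mu^{\frac12}\|\Pi_\mu f_q\|_2$. By \eqref{Pi}, $\|c_q\|_{\ell^2}\lesssim\lambda^{\frac18}Y^2$. The same argument for $f$, with $\lambda=1$, proves \eqref{Triple}. Summing over squares gives in addition
\begin{equation}\label{TripleSum}
\sum_{q\sim q'}\sup_h\|f_q^3f_{q'}^h\|_1\lesssim\lambda^{\frac18}\lambda^{-\frac78}Y^4=\lambda^{-\frac34}Y^4.
\end{equation}

\emph{Proof of \eqref{Mean}.} We first claim that for $\lambda$-squares $q,r$ and each $h$,
\begin{equation}\label{FarSum}
\sum_{|\K_q-\K_r|\ge2K\lambda}\|f_q^hf_r\|_2^2\lesssim\lambda^{-\frac34}Y^4.
\end{equation}
Consider the pairs with $2K\theta\le|\K_q-\K_r|<4K\theta$, where $\theta\ge\lambda$ is dyadic. Any $\theta$-squares $p,p'$ meeting $q,r$ satisfy $p\sim p'$. By \eqref{Square}, these pairs contribute at most a constant times
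\[
\sum_{p\sim p'}\|M_\lambda f_p^h\,M_\lambda f_{p'}\|_2^2\lesssim\lambda\theta^{-\frac74}Y^4.
\]
Summing in $\theta$ proves the claim.

Now let $\lambda=\nu/(16K)$. Move the kernel of $P_\nu$ onto $|f^{h'}|^2$ and use \eqref{Square}. The first term in \eqref{Mean} is then bounded by
\[
\sup_{h_1,h_2}\ \sum_r\ \sum_{4K\lambda\le|\K_q-\K_{q'}|\le64K\lambda}\||f_r|^2f_q^{h_1}f_{q'}^{h_2}\|_1.
\]
When $\K_r$ is at distance at least $2K\lambda$ from both $\K_q$ and $\K_{q'}$, we apply \eqref{FarSum}. If instead, say, $|\K_r-\K_q|<2K\lambda$, then $r\sim q'$ and $q\sim q'$. In that case we use $|f_r|^2|f_q^{h_1}|\le|f_r|^3+|f_q^{h_1}|^3$ and \eqref{TripleSum}. The second term in \eqref{Mean} is controlled by the first, since $|P_\nu(f\bar f^h)|\le L(|f|^2)$.
\end{proof}

\section{Local well-posedness and energy estimates}\label{sect:AP}

The local theory that we need is an instance of the energy method; compare \cite{Kenig,LPS}.

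\begin{prop}\label{prop:LWP}
Let $k\ge3$ be an integer and $u_0\in H^{k,0}$. For some $T>0$ depending only on $\|u_0\|_{H^{3,0}}$, there is a unique solution $u\in C(I;H^{k,0})$ of \eqref{CC} with $u,u_x\in L^4L^\infty$. It depends continuously on $u_0$.
\end{prop}

\begin{proof}
For fixed $\xi$ the linear flow is a Schr\"odinger flow in $y$. Its $L^4_tL^\infty_y$ estimate gives
\[
\|S(t)f\|_{L^4L^\infty}\lesssim\int|\xi|^{\frac14}\|\hat f(\xi,\cdot)\|_{L^2}\,d\xi\lesssim\|f\|_{H^{1,0}}.
\]
Together with the usual product and commutator estimates in $x$, this yields
\begin{gather*}
\|u\|_{L^4L^\infty}+\|u_x\|_{L^4L^\infty}\lesssim\|u_0\|_{H^{2,0}}+T^{\frac34}\|u\|_{L^4L^\infty}\|u\|_{L^\infty H^{3,0}},\\
\tfrac d{dt}\|u\|_{H^{k,0}}^2\lesssim_k\|u_x\|_{L^\infty}\|u\|_{H^{k,0}}^2,\qquad\tfrac d{dt}\|u-\tilde u\|_{L^2}^2\le\|u_x\|_{L^\infty}\|u-\tilde u\|_{L^2}^2
\end{gather*}
for solutions $u,\tilde u$. The equation projected to $|\xi|\le n$ is solved by contraction in $C(I;L^2)\cap L^4L^\infty$, and its solutions obey the first two bounds uniformly in $n$. They obey the difference bound up to an error that vanishes as $n\to\infty$, so they converge in $C(I;L^2)$. The difference bound also gives uniqueness. Continuity in $H^{k,0}$, in time and in the data, follows from the Bona--Smith argument \cite{BS}.
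\end{proof}

We call a solution \emph{smooth} if $u_0\in L^2$ and $\hat u_0$ is supported in $n^{-1}\le|\xi|\le n$ for some $n$. Then $u\in C(I;\dot H^{s,0})$ and $\Lin u\in L^4(I;\dot H^{s,0})$ for all $s\ge-1$, on any compact interval of existence.

A wave forces a second harmonic, which travels with the wave and not at its own group velocity. We remove it by means of
\[
H=\sum B(u_1,u_2),
\]
where the sum is over all ordered pairs of close cells of the same sign. In coordinates normalized at a positive cell $Q$, the part of $H$ with frequencies in $\Disc_4$ involves only $O(1)$ cells, all within $0.03$ of $\frac12\K_*$. For these cells
\begin{equation}\label{Harm}
H_Q=\sum L(u_1,u_2).
\end{equation}
We measure the solution by the sequence
\[
a_Q=a_Q(I)=\|u_Q\|_{L^\infty L^2}+\|u_Q+H_Q\|_{X_Q}+\|u\|_{Y_Q}.
\]
It is monotone and subadditive in the interval. From now on $-\frac1{10}\le s\le4$.

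For a smooth solution, $\|a\|_{\ell^2_s}$ is finite. More precisely, uniformly for $t$ in compact intervals of existence,
\begin{equation}\label{Short}
\|a([t,t+\tau])\|_{\ell^2_s}\lesssim\big(1+\|u(t)\|_{\dot H^{\frac14,0}}\big)\|u(t)\|_{\dot H^{s,0}}+o(1)\qquad\text{as }\tau\to0.
\end{equation}
To see this, bound one factor in \eqref{Harm} by Bernstein's inequality, and apply \eqref{Member1} to the other factor and to $u_Q$. For the last term, \eqref{Star} gives $\|u\|_{Y_Q}\lesssim(N_Q^2\tau)^{\frac14}\sum_{d_{QQ'}\le10}\|u_{Q'}\|_{L^\infty L^2}$.

The heart of the paper is the following a priori bound:

\begin{prop}\label{prop:NRG}
There exists $\epsilon>0$ such that every smooth solution on $I$ with $\|a\|_{\ell^2_{1/4}}\le\epsilon$ satisfies
\[
\|a\|_{\ell^2_s}\lesssim\|u(0)\|_{\dot H^{s,0}},\qquad-\tfrac1{10}\le s\le4.
\]
\end{prop}

We assume the hypothesis of this proposition until the end of Section~\ref{sect:Close}. As in \cite{Tao} we use a frequency envelope, $e_Q=\sum_{Q'}d_{QQ'}^{-10}a_{Q'}$. There are $O(R)$ cells $Q'$ with $d_{QQ'}\le R$, so Schur's test and \eqref{Triangle} give
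\[
a_Q\lesssim e_Q,\qquad e_{Q'}\lesssim d_{QQ'}^{10}e_Q,\qquad\|e\|_{\ell^2_s}\sim\|a\|_{\ell^2_s}.
\]
In coordinates normalized at $Q$ we have $e_Q\lesssim\epsilon$. There \eqref{L48} and Bernstein's inequality give
\begin{equation}\label{Lp}
\|u_Q\|_{L^4L^8}+\|u_Q\|_6+\|u_Q\|_\infty\lesssim e_Q,\qquad\|H_Q\|_{L^2L^4}+\|H_Q\|_{L^\infty(L^1\cap L^\infty)}\lesssim e_Q^2.
\end{equation}

\begin{lem}\label{lem:Transfer}
Lemma~\ref{lem:Bil} remains true if $f$ and $\|f\|_{X_Q}$ are replaced by $u_Q$ and $e_Q$, or if $f'$ and $\|f'\|_{X_{Q'}}$ are replaced by $u_{Q'}$ and $e_{Q'}$, or both.
\end{lem}

\begin{proof}
Write $u_Q=(u_Q+H_Q)-H_Q$. For $[\cdot,\cdot]_*$, the term $H_Q$ is handled by \eqref{Star} and \eqref{Lp}.

For $[\cdot,\cdot]$, normalize at $Q'$ and let $\|f'\|_{X_{Q'}}=1$. If $d_{QQ'}\le10$, then
\[
[H_Q,f']\le\|H_Q\|_{L^2L^4}\|f'\|_{L^\infty L^4}\lesssim e_Q.
\]
Otherwise the cells $Q_1$ in \eqref{Harm} are not close to $Q'$. Bounding one factor in $L^\infty$ gives
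\[
[u_Q,f']\lesssim\beta_{QQ'}e_Q+\epsilon\sum_{Q_1}[u_1,f'].
\]
We iterate this inequality. At each step $\beta_{QQ'}e_Q$ changes by a bounded factor, so the resulting series converges geometrically. The remainder tends to zero, because $[u_1,f']\le|I|^{\frac12}\|u_1\|_\infty\|f'\|_{L^\infty L^2}$ stays bounded. This proves the estimate for $[u_Q,f']$. Repeating the argument with $f'=u_{Q'}/e_{Q'}$, and using the case just proved for $[u_Q+H_Q,u_{Q'}]$, completes the proof.
\end{proof}

\section{The normal form}\label{sect:NF}

In this section and the next we fix a positive cell $Q_0$ and normalize there. A cell is \emph{inner} if it meets $\pm\Disc_5$. Let $\phi$ be the sum of $u_Q$ over the positive inner cells, and let $\tilde P$ be a smooth multiplier equal to $1$ on $\Disc_3$ and supported in $\Disc_4$. We set
\[
u^{\mathrm o}=u-\phi-\bar\phi,\qquad b_\nu=P_\nu u,\qquad b=\sum_{\nu\le\delta/2}b_\nu,\qquad u'=u-b.
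\]

\subsection{Quadrilinear estimates}

\begin{defn}
A \emph{test function} is a function $g$ of one of the following two kinds.
\begin{enumerate}
\item A translate of $u_{Q'}/e_0$, where $Q'$ meets $\Disc_4$.
\item A function with $\|g\|_4+\|g\|_{L^\infty L^4}\le1$ such that $[g,u_Q]\le\beta_{Q_0Q}e_Q$ and $[g,u_Q]_*\le d_{Q_0Q}^Ce_Q$ for all $Q$ not close to $Q_0$. Here $C$ is the exponent in Lemma~\ref{lem:Transfer}, and we put $Q'=Q_0$.
\end{enumerate}
We define $\|G\|_\Nn=\sup_g\|gG\|_1$, with the supremum over all test functions.
\end{defn}

The norm $\Nn$ is translation invariant and monotone in $|G|$. By Lemma~\ref{lem:Transfer}, any $g$ is a test function multiplied by $O(\|g\|_{X_{Q_0}}+\|g\|_4)$. For every test function and $\nu\le\delta$, \eqref{Sum} and Bernstein's inequality give
\begin{equation}\label{Low}
[g,b_\nu]+\nu^{-\frac12}\|b_\nu\|_\infty\lesssim\sum_{N\lesssim\nu}N^{\frac12}e(N)\lesssim\epsilon\nu^{\frac14}.
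\end{equation}

\begin{lem}\label{lem:Quad}
\textup{(a)} If $Q_1+Q_2+Q_3$ meets $\Disc_4$ and the three cells are not all inner, then
\[
\|L(u_1,u_2,u_3)\|_\Nn\lesssim\beta_{01}\beta_{23}\,e_1e_2e_3.
\]
\textup{(b)} Let $Q_1,Q_2$ be positive with $d_{01},d_{02}\le10$. Let $g$ be a test function, or a translate of $u_{Q'}/e_0$ with $Q'$ inner. Then for $\nu\le1$,
\[
\|g^2P_\nu(u_1\bar u_2^h)\|_1\lesssim\nu^{-\frac34}e_0^2,\qquad\|P_\nu(u_1\bar u_2^h)\|_2\lesssim\nu^{-\frac38}e_0^2.
\]
\textup{(c)} If $g$ is a test function and $\nu\le\delta$, then $\|gP_\nu(u^2)\|_\Nn\lesssim\nu^{-\frac34}\epsilon^2$.
\end{lem}

\begin{proof}
(a) Let $g$ be a test function with cell $Q'$. None of $Q',Q_1,Q_2,Q_3$ is close to all the others, since then all would be inner. Hence either the four cells split into two pairs that are not close, or three of them are pairwise close and the fourth is close to none of these.

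In the first case we apply Lemma~\ref{lem:Transfer} to each pair. If the pairing $(Q',Q_1),(Q_2,Q_3)$ is available, this is the claim. If not, one of those two pairs is close, and \eqref{Triangle} shows that any other pairing gives a bound at least as good.

In the second case all four cells satisfy $d_{Q_0Q}\lesssim1$. Indeed, if $Q_1,Q_2,Q_3$ are the close cells, they lie near $\pm\K_*$ or $\pm\frac13\K_*$. If $Q'$ is one of the close cells, the remaining cell lies within $0.2$ of $\pm\K_*$ or $3\K_*$. We now use $\|g_1g_2g_3g_4\|_1\le\prod_{j\le3}\|g_j^3g_4\|_1^{1/3}$, where $g_4$ belongs to the remaining cell. Each factor is bounded by \eqref{Triple} and Lemma~\ref{lem:Transfer}. The exception is when $g_j$ is a test function of the second kind, and then $\|g_j^3g_4\|_1\le\|g_j\|_4^2[g_j,g_4]$.

(b) The second estimate follows from \eqref{Mean}, normalized at $Q_1$, if the cells are close, and from Lemma~\ref{lem:Transfer} if they are not. It implies the first estimate when $\|g\|_4\le1$.

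Now let $g$ be a translate of $u_{Q'}/e_0$. If neither $Q_1$ nor $Q_2$ is close to $Q'$, use Lemma~\ref{lem:Transfer} twice. Suppose that $Q_1$ is close to $Q'$. If $Q_2$ is close to neither of them, use \eqref{Triple} as in (a). Otherwise, after normalizing at $Q'$, all three cells lie in $\Disc_{1/4}$, and \eqref{Mean} applies.

(c) For $\nu\le\delta$ we have
\begin{equation}\label{SplitU}
P_\nu(u^2)=P_\nu U+P_\nu((u^{\mathrm o})^2).
\end{equation}
Here $U$ is the sum of the products $u_1u_2$ in which at least one cell is inner and $Q_1+Q_2$ meets $\{|\K|\le2\delta\}$. There are $O(1)$ such products, and (b) applies to each. For the second term use $[g,u^{\mathrm o}]\lesssim\epsilon$, which follows from \eqref{Sum}.
\end{proof}

\subsection{The reduced equation}
We now remove all quadratic interactions except those with $b$, by setting
\[
\psi=\tilde P\big(u+B(u',u')\big).
\]

\begin{prop}\label{prop:Reduced}
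There is a sequence $r=(r_Q)$ with
\begin{equation}\label{rBound}
\|r\|_{\ell^2_s}\lesssim\epsilon\|e\|_{\ell^2_s}
\end{equation}
such that the following holds for each $Q_0$. We have $r_0\gtrsim e_0^2$, and
\begin{gather}
\psi=\tilde Pu+\tilde PH+R,\qquad\|R\|_{X_{Q_0}}+\|R\|_2\lesssim r_0,\label{Decomp}\\
\Lin\psi=\tilde P\big(\partial_x(b\phi)+iV\phi\big)+G,\qquad\|G\|_\Nn\lesssim\epsilon r_0,\label{Reduced}
\end{gather}
where $V=L(\phi,\bar\phi)$ is real-valued.
\end{prop}

\begin{proof}
Put $W_j=W_{0j}$ and $n_j=\min\{1,N_j\}$, and define
\[
\sigma=\sum_Q\la N_Q\ra^{\frac12}\beta_{Q_0Q}e_Q,\qquad\tau=\sum_{N_Q\ge\frac1{10}}\beta_{Q_0Q}e_Q.
\]
As $Q_0$ ranges over the cells of level $1$, \eqref{Sum4} gives
\begin{equation}\label{SigmaTau}
\|\sigma\|_{\ell^4}\lesssim\epsilon,\qquad\|\tau\|_{\ell^4}\lesssim\sum_{N\ge\frac1{10}}N^{-\frac38}e(N).
\end{equation}

\emph{The symbol.} Let $B_{12}=\tilde PB(u_1',u_2')$. We need only consider \emph{active} pairs: those for which $Q_1+Q_2$ meets $\Disc_4$ and both cells meet $\{|\K|\ge\delta/2\}$. The latter condition gives $n_j^2W_j\gtrsim1$. If $N_2\le N_1$, then $N_1\sim\max\{1,N_2\}$, and the second identity in \eqref{Res} yields
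\begin{equation}\label{Active}
n_1^2W_1\sim n_2^2W_2,\qquad W_{12}\sim N_1+N_1^{-2}W_2.
\end{equation}
The symbol of $B$ is
\[
\frac{\xi_1}{2\xi_2}\Big(\frac{2\xi_1^2}{\max_j|\xi_j|}+(v_0-v_2)^2\Big)^{-1},
\]
where the signs of the cells determine which $|\xi_j|$ is largest. Regard $\K_0,\K_1,\K_2$ as independent variables, each in the normalized coordinates of its own cell. Then this symbol and its derivatives are $O(\theta_{12})$, where
\[
\theta_{12}=(W_1W_2)^{-\frac12}\sim\frac{N_1}{N_2W_2}.
\]
So on these two cells $\tilde PB=\theta_{12}L$.

More precisely, let $\mu_j$ be the sum of the unit mass at $0$ and the measure given by $w\,dz$ in the coordinates normalized at $Q_j$. Set
\[
m_{12}=\iint\big\|1_{\Disc_4}(D)\big((u_1')^{h_1}(u_2')^{h_2}\big)\big\|_2\,d\mu_1(h_1)\,d\mu_2(h_2).
\]
Then $\|B_{12}\|_2\lesssim\theta_{12}m_{12}$ and $\|\tilde P\partial_x(u_1'u_2')\|_2\lesssim m_{12}$. Bernstein's inequality, applied to $u_2$ if $N_2\le1$ and to the output otherwise, gives
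\begin{equation}\label{FixedTime}
\|B_{12}\|_{L^\infty L^2}\lesssim\theta_{12}n_2^{\frac54}e_1e_2\lesssim\beta_{01}\beta_{02}e_1e_2.
\end{equation}
The sum of the right side over active pairs is $O(\sigma\tau)$. The same fixed time estimate applies with $\Lin u$ in either slot, so we may differentiate the sum term by term. By \eqref{NF},
\[
\Lin B_{12}=-\tfrac12\tilde P\partial_x(u_1'u_2')+G_{12},\qquad G_{12}=\tilde PB(u_1',\Lin u_2')+\tilde PB(\Lin u_1',u_2').
\]

\emph{The cubic terms.} In this step $N_1,N_2$ are not ordered. The equation gives
\[
\tilde PB(u_1',\Lin u_2')=N_2\theta_{12}\sum L(u_1,u_3,u_4),
\]
summed over the $Q_3,Q_4$ for which $Q_1+Q_3+Q_4$ meets $\Disc_4$. We may assume $N_4\le N_3$. With the same range of summation, let
\[
\gamma_{12}=N_2\theta_{12}\sum\min\{\beta_{03}\beta_{14},\,\beta_{04}\beta_{13}\}\,e_1e_3e_4.
\]
By Lemma~\ref{lem:Quad}(a), $G_{12}$ is $O(\gamma_{12}+\gamma_{21})$ in $\Nn$, apart from the terms with three inner cells. By \eqref{Lp}, those terms obey the same bound in $L^2$. We claim that
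\begin{equation}\label{Gamma}
\sum_{\text{active}}\gamma_{12}\lesssim\epsilon\sigma\tau.
\end{equation}

Given $Q_1$ and $N_2$, \eqref{Active} determines $W_2$ up to a constant. So there are $O((W_2/N_2)^{\frac12})$ choices of $Q_2$. Since $N_2\lesssim\la N_1\ra$,
\[
\sum_{Q_2}N_2\theta_{12}\lesssim\la N_1\ra^{\frac12}W_1^{-\frac12}.
\]
If $N_1\ge\frac1{10}$, this is $O(\la N_1\ra^{\frac12}\beta_{01})$. We choose $\beta_{03}\beta_{14}$ and sum over $Q_4$ by \eqref{Sum}, gaining $\epsilon$. Either $N_3\ge\frac1{10}$ or $N_1\le2$, and in both cases the remaining sum is $O(\sigma\tau)$.

If $N_1<\frac1{10}$, then $N_3\ge\frac1{10}$, and we choose $\beta_{04}\beta_{13}$. From $W_3\lesssim W_1+W_{13}$ we get
\[
W_1^{-\frac12}\beta_{13}\lesssim\beta_{03}(\beta_{01}+\beta_{13}).
\]
The sums over $Q_1$, $Q_3$ and $Q_4$ now give $\epsilon$, $\tau$ and $\sigma$ respectively. This proves \eqref{Gamma}.

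\emph{Proof of \eqref{Decomp} and \eqref{rBound}.} The close pairs of equal sign make up $\tilde PH$. Let $R$ be the sum of the other $B_{12}$, and again take $N_2\le N_1$. The function $B_{12}$ is a test function multiplied by $O(\|B_{12}\|_{X_{Q_0}}+\|B_{12}\|_2)$. Hence \eqref{Member1} gives
\[
\|B_{12}\|_{X_{Q_0}}^2+\|B_{12}\|_2^2\lesssim\|B_{12}(0)\|_{L^2}^2+\theta_{12}m_{12}^2+\big(\|B_{12}\|_{X_{Q_0}}+\|B_{12}\|_2\big)(\gamma_{12}+\gamma_{21}).
\]
In view of \eqref{FixedTime} and \eqref{Gamma}, it remains to sum $\theta_{12}^{1/2}m_{12}$.

If $N_1\le10$, the cells are not close, because close cells of opposite sign at such levels are not active. Lemma~\ref{lem:Transfer} and \eqref{Active} give
\[
\theta_{12}^{\frac12}m_{12}\lesssim\theta_{12}^{\frac12}\beta_{12}e_1e_2\lesssim\beta_{01}\beta_{02}e_1e_2,
\]
and the sum is $O(\sigma\tau)$. So \eqref{Decomp} holds with
\[
r_0=\sigma\tau+\sum_{N_1>10}\theta_{12}^{\frac12}m_{12}.
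\]

If $N_1>10$, then $N_2\sim N_1$, the signs are opposite, $u_j'=u_j$ and $\theta_{12}\lesssim W_{12}^{-1}$. As $Q_0$ ranges over level $1$, the corresponding sets $\Disc_4$ have bounded overlap, while the measures $\mu_j$ do not change. Therefore
\[
\|m_{12}\|_{\ell^2(Q_0)}\lesssim\sup_h\|1_{|\xi|\ge\frac12}(D)(u_1^hu_2)\|_2\lesssim N_1^{\frac38}\beta_{12}e_1e_2.
\]
For cells that are not close, the last step is Lemma~\ref{lem:Transfer}. For close cells it is \eqref{Mean}, normalized at $Q_1$ and summed over $\nu\gtrsim N_1^{-1}$. By Schur's test, for fixed levels,
\[
\sum_{Q_1,Q_2}N_1^{\frac38+\frac34}W_{12}^{-1}e_1e_2\lesssim N_1^{\frac18}e(N_1)e(N_2)\lesssim\epsilon N_1^{-\frac18}e(N_1).
\]
Combining this with \eqref{SigmaTau}, setting $r_{-Q}=r_Q$ and undoing the normalization, we obtain
\[
r(M)\lesssim\epsilon\sum_{N\ge M/10}(M/N)^{\frac18}e(N).
\]
This implies \eqref{rBound}, since $s\ge-\frac1{10}>-\frac18$.

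\emph{Proof of \eqref{Reduced}.} By Fourier support, $\frac12\tilde P(u^2-(u')^2)=\tilde P(b\phi)$. By \eqref{Gamma} we may put into $G$ all cubic terms except those with three inner cells. These add up to
\[
2\tilde PB\big(\phi,(1-P_{\le\delta/2})\partial_x|\phi|^2\big)+\tilde PB(\bar\phi,\partial_x\phi^2).
\]
By \eqref{LowHigh}, the first term is a sum of $O(1)$ expressions $L(\phi,P_\nu|\phi|^2)$ with $\nu\ge\delta$. Lemma~\ref{lem:Quad}(b) bounds it in $\Nn$ by $e_0^3\lesssim\epsilon r_0$.

For the second term, let $-\K_1,\K_3,\K_4$ be the frequencies of $\bar\phi,\phi,\phi$. The symbol of $B(\bar\phi,\partial_x\phi^2)$ is $i\mathsf t(\K_1,\K_3,\K_4)$, where $\mathsf t$ is smooth and real on $\Disc_7^3$. With $\K'=\frac12(\K_1+\K_4)$, Taylor's formula gives
\[
\mathsf t(\K_1,\K_3,\K_4)=\mathsf t(\K',\K',\K')+(\K_3-\K_1)\cdot\mathsf t_3+(\K_4-\K_1)\cdot\mathsf t_4
\]
with $\mathsf t_3,\mathsf t_4$ smooth. The first summand is real and symmetric in $\K_1,\K_4$, so it produces $iV\phi$ with $V$ real. The other two produce superpositions of $\phi^{h_1}\nabla(\phi^{h_2}\bar\phi^{h_3})$. By Lemma~\ref{lem:Quad}(b), these have $\Nn$ norm $\lesssim\sum_{\nu\le1}\nu^{1-\frac34}e_0^3\lesssim\epsilon r_0$.
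\end{proof}

We record some consequences. Put
\[
\ee=e_0+r_0\lesssim\epsilon,\qquad Z=\tilde PH+R.
\]
By \eqref{Lp} and the proof of Lemma~\ref{lem:Transfer}, $\tilde PH$ is a test function multiplied by $O(e_0^2)$. So $\psi$ is a superposition of test functions with total weight $O(\ee)$.

The first term on the right of \eqref{Reduced} is $O(\epsilon\ee)$ in $L^2$, by Lemma~\ref{lem:Transfer} and \eqref{Lp}. With \eqref{Low} this gives
\begin{equation}\label{bL}
\|b_\nu^h\Lin\psi\|_\Nn\lesssim\nu^{\frac14}\epsilon^2\ee.
\end{equation}
Finally,
\begin{equation}\label{Z}
\|Z\|_{L^2L^4}+\|Z\|_{L^\infty L^2}\lesssim r_0,\qquad\|bZ^h\|_\Nn+\|VZ^h\|_\Nn\lesssim\epsilon r_0.
\end{equation}
For the part $R\in L^2$, the last bound follows from $[g,b]+[g,V]\lesssim\epsilon$, where we use $V\in L^2L^4$. For the part $L(u_1,u_2)$, pair $u_1$ with the test function and $u_2$ with $b$ or $V$.

\subsection{Localization to small squares}
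Let $\chi=\chi_q$ for a $\lambda$-square with $\K_q\in\Disc_1$ and $q\subset\Disc_2$, or let $\chi=\varphi_{Q_0}$ and $\lambda=\delta$. Put
\[
f=\chi(D)\psi,\qquad E=\chi(D)\partial_x(b\psi)-T_bf.
\]
Let $B_\chi$ be the normal form of the bilinear map $(b,\psi)\mapsto E$, and put $A=B_\chi(b,\psi)$.

\begin{lem}\label{lem:Comm}
We have
\begin{equation}\label{fEq}
\Lin f=T_bf+iVf+E+G',\qquad\Lin A=-E+G'',
\end{equation}
where $\|E\|_2\lesssim\epsilon\ee$ and $|A|\lesssim\lambda^{-\frac14}\epsilon L(|\psi|)$, and
\begin{gather}
\|G'\|_\Nn+\|G''\|_\Nn+\ee^{-1}\|A\,\Lin f\|_1\lesssim\lambda^{-\frac34}\epsilon\ee,\label{Comm1}\\
\|A\|_2+\|A\|_{L^\infty L^2}\lesssim\lambda^{-\frac34}\epsilon\ee.\label{Comm2}
\end{gather}
For $\chi=\chi_q$, indicate the dependence on $q$ by a subscript. Then \eqref{Comm1} holds with $\sup_q|\cdot|$ inside each norm, and \eqref{Comm2} holds for $(\sum_q|A_q|^2)^{1/2}$. Moreover
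\begin{equation}\label{Comm3}
\sum_q\alpha_q^2\lesssim\epsilon^2\ee^2,\qquad\text{where}\quad\alpha_q=\|bf_q\|_2+\lambda\|A_q\|_2+\|(D-\K_q)A_q\|_2.
\end{equation}
\end{lem}

\begin{proof}
The Fourier transforms of $\phi$ and $\psi-Z$ agree on $\Disc_3$. So \eqref{Reduced} gives the first equation in \eqref{fEq} with
\[
G'=\chi(D)G-\chi(D)\partial_x(bZ)-iV\chi(D)Z+i[\chi(D),V]\phi.
\]
The first three terms are bounded by \eqref{Reduced} and \eqref{Z}. For the commutator we have $[\chi(D),P_\nu V]\phi=\min\{1,\nu/\lambda\}L(P_\nu V,\phi)$. We then use Lemma~\ref{lem:Quad}(b) and
\begin{equation}\label{Geom}
\sum_{\nu\le1}\min\{1,\nu/\lambda\}\,\nu^{-\frac34}=\sum_{\nu\le1}\frac{\nu^{\frac14}}{\max\{\nu,\lambda\}}\lesssim\lambda^{-\frac34}.
\end{equation}

The symbol of $E$ is $im$, where
\[
m=\xi_0\big(\chi(\K_0)-\chi(\K_2)\big)+\tfrac12\xi_1\chi(\K_2).
\]
When $|\K_1|\sim\nu\le\lambda$ we write the difference as $\int_0^1\K_1\cdot\nabla\chi(\K_2+\theta\K_1)\,d\theta$. With \eqref{LowHigh} we obtain
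\begin{equation}\label{Bchi}
B_\chi(b_\nu,\psi)=\max\{\nu,\lambda\}^{-1}L(b_\nu,\psi).
\end{equation}
The bounds for $E$ and $A$ now follow from \eqref{Low} and \eqref{Geom}, and the bound for $A\,\Lin f$ from \eqref{bL}. By \eqref{NF}, $G''=B_\chi(\Lin b,\psi)+B_\chi(b,\Lin\psi)$. Since $\Lin b_\nu=\nu L(P_\nu(u^2))$, the first term is bounded by Lemma~\ref{lem:Quad}(c) and \eqref{Geom}. The second is bounded by \eqref{bL} and \eqref{Geom}.

In these formulas $q$ enters only through kernels $e^{i\K_q\cdot h}\lambda^2\kappa(\lambda h)$, with $\kappa$ a fixed Schwartz function. Taking absolute values gives majorants independent of $q$. Each term of $A_q$ or $bf_q$ contains exactly one such kernel, so \eqref{Bessel} gives the square sums.

It remains to treat $(D-\K_q)A_q$. Let $\tilde\chi(\K)=(\K-\K_q)\chi(\K)$. Then
\[
(\K_0-\K_q)m=\xi_0\big(\tilde\chi(\K_0)-\tilde\chi(\K_2)-\K_1\chi(\K_2)\big)+\tfrac12\xi_1\big(\tilde\chi(\K_2)+\K_1\chi(\K_2)\big).
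\]
Since $\nabla\tilde\chi$ is a bump function of size $1$, each term carries a factor $\K_1$ with no loss in $\lambda$. So $(D-\K_q)B_\chi(b_\nu,\psi)$ has the form \eqref{Bchi} with coefficient $1$, and \eqref{Comm3} follows from \eqref{Bessel} and \eqref{Low}.
\end{proof}

\section{Proof of the energy estimate}\label{sect:Close}

\subsection{The estimate in $X_{Q_0}$}
Take $\chi=\varphi_{Q_0}$ in Lemma~\ref{lem:Comm} and let $F=f+A$. This function has Fourier support within $5\delta$ of $\K_*$. It satisfies $|F|\le L(|\psi|)$ and
\begin{equation}\label{FEq}
\Lin F=T_bF+iVF+\tilde G,\qquad\tilde G=G'+G''-T_bA-iVA,\qquad\|\tilde G\|_\Nn\lesssim\epsilon\ee.
\end{equation}
The last two terms of $\tilde G$ are bounded using $\|A\|_2\lesssim\epsilon\ee$ and $[g,b]+[g,V]\lesssim\epsilon$. Since $V$ is real and $\|b\|_\infty\lesssim\epsilon$, \eqref{Member2} gives
\[
\|F\|_{X_{Q_0}}^2\lesssim\|F(0)\|_{L^2}^2+\epsilon\ee^2.
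\]
By \eqref{Member1} and Lemma~\ref{lem:Comm}, $\|A\|_{X_{Q_0}}\lesssim\epsilon\ee$. Now $u_{Q_0}+H_{Q_0}=F-A-R_{Q_0}$, so \eqref{Decomp} and \eqref{Lp} yield
\begin{equation}\label{XFinal}
\|u_{Q_0}\|_{L^\infty L^2}+\|u_{Q_0}+H_{Q_0}\|_{X_{Q_0}}\lesssim\|u_{Q_0}(0)\|_{L^2}+r_0+\epsilon^{\frac12}e_0.
\end{equation}

\subsection{The estimate in $Y_{Q_0}$}\label{sect:Y}
For small $\lambda$ the correction $A_q$ may be larger than $f_q$. We therefore use it only to first order. Let $\rho_q=|f_q|^2$ and $\rho_q'=2\Re(A_q\bar f_q)$. By \eqref{Flux} and \eqref{fEq},
\begin{align*}
\partial_t\rho_q+\nabla\cdot\big(J(f_q,f_q)-(b\rho_q,0)\big)&=\varsigma_q+g_q,\\
\partial_t\rho_q'+\nabla\cdot2\Re J(A_q,f_q)&=-\varsigma_q+g_q',
\end{align*}
where
\[
\varsigma_q=2\Re(\bar f_qE_q),\qquad g_q=2\Re(\bar f_qG_q'),\qquad g_q'=2\Re\big(\bar f_qG_q''+A_q\overline{\Lin f_q}\big).
\]
For $q\sim q'$ let $n$ be the direction of $\vel(\K_q)-\vel(\K_{q'})$. Since $\vel$ is bi-Lipschitz on $\Disc_5$, this vector has length comparable to $|\K_q-\K_{q'}|\ge K\lambda$. We apply \eqref{Morawetz} to
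\[
\mathcal I_{qq'}=(\rho_q,\rho_{q'})+(\rho_q',\rho_{q'})+(\rho_q,\rho_{q'}').
\]
Here $s_0$ is chosen, for each pair, so as almost to attain the supremum
\[
\mathcal M_{qq'}^2=\sup_{s_0}\int_I\int\tilde\rho_q\tilde\rho_{q'}\,ds\,dt.
\]
As in Lemma~\ref{lem:Bil}, $[f_q,f_{q'}]_*\lesssim\mathcal M_{qq'}$.

\emph{Flux terms.} These do not change if we subtract $\vel(\K_{q'})$ times the density from every flux. Taylor's formula gives
\[
J(g,f_q)=\vel(\K_q)g\bar f_q+L\big((D-\K_q)g,\bar f_q\big)+\lambda L(g,\bar f_q).
\]
So the terms without $b$ or $A$ contribute at least $(cK-C)\lambda\mathcal M_{qq'}^2$, with $c,C$ independent of $K$. We fix $K\ge100$ so that $cK\ge2C$.

On any line, $f_q$ and $f_{q'}$ have $L^2$ norm $O(\lambda^{\frac12}\ee)$ by Bernstein's inequality. A term with exactly one factor $b$ or $A$ is a product of one of the functions in \eqref{Comm3} with three factors $f_q$ or $f_{q'}$, among which both occur. By the Cauchy--Schwarz inequality it is
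\[
O\big(\lambda^{\frac12}\ee\,(\alpha_q+\alpha_{q'})\,\mathcal M_{qq'}\big).
\]
The only other terms pair $\rho_q'$ with $b\rho_{q'}$, or the reverse. They are $O(\ee^2\alpha_q\alpha_{q'})$. Hence the flux terms, integrated in time, are at least
\[
c\lambda\mathcal M_{qq'}^2-C\ee^2(\alpha_q^2+\alpha_{q'}^2).
\]

\emph{Source terms.} The terms $(\varsigma_q,\rho_{q'})$ cancel. What remains is
\[
(g_q+g_q',\rho_{q'})+(\rho_q',\varsigma_{q'}+g_{q'}),
\]
together with the symmetric expression. At each time $\sum_q\|\rho_q\|_{L^1}\lesssim\|\psi\|_{L^2}^2\lesssim\ee^2$. Lemma~\ref{lem:Comm} gives
\begin{equation}\label{Sources}
\big\|\sup_q(|g_q|+|g_q'|)\big\|_1+\Big\|\sum_q\|\rho_q'\|_{L^1_z}\Big\|_{L^2_t\cap L^\infty_t}\lesssim\lambda^{-\frac34}\epsilon\ee^2.
\end{equation}
To avoid incurring this loss twice, we write $\varsigma_q+g_q=2\Re\big(\bar f_q(\chi_q(D)\Lin\psi-T_bf_q)\big)$. Since $\Lin\psi$ is $O(\epsilon\ee)$ in $L^2+\Nn$,
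\[
\big\|\sup_q\|\varsigma_q+g_q\|_{L^1_z}\big\|_{L^2_t+L^1_t}\lesssim\epsilon\ee^2.
\]
Each $q$ has $O(1)$ partners $q'$. So the source terms, summed over all pairs and integrated in time, are $O(\lambda^{-\frac34}\epsilon\ee^4)$.

\emph{Conclusion.} By \eqref{Sources}, at each time $\sum|\mathcal I_{qq'}|\lesssim\|\psi\|_{L^2}^4+\lambda^{-\frac34}\epsilon\ee^4$. Collecting terms and using \eqref{Comm3}, we obtain
\[
\lambda\sum_{q\sim q'}[f_q,f_{q'}]_*^2\lesssim\|\psi\|_{L^\infty L^2}^4+\lambda^{-\frac34}\epsilon\ee^4.
\]
Now $u_q=f_q-Z_q$. By \eqref{Star} and \eqref{Z}, the terms containing $Z$ contribute $O(r_0^2\ee^2)$ to $\sum[u_q,u_{q'}]_*^2$. Therefore
\begin{equation}\label{YFinal}
\|u\|_{Y_{Q_0}}\lesssim\|\tilde Pu\|_{L^\infty L^2}+(r_0\ee)^{\frac12}+\epsilon^{\frac14}\ee.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:NRG}]
The first term on the right of \eqref{YFinal} is controlled by \eqref{XFinal} for the $O(1)$ cells meeting $\Disc_4$. Take the $\ell^2_s$ norms of \eqref{XFinal} and \eqref{YFinal} and apply \eqref{rBound}. This gives
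\[
\|a\|_{\ell^2_s}\lesssim\|u(0)\|_{\dot H^{s,0}}+\epsilon^{\frac14}\|a\|_{\ell^2_s}.
\]
The left side is finite, so the last term can be absorbed when $\epsilon$ is small.
\end{proof}

\section{Global solutions}\label{sect:Global}

\subsection{Proof of global existence}
First let $u$ be a smooth solution satisfying \eqref{Small}, and fix a compact interval of existence. Suppose that $\|a([0,T])\|_{\ell^2_{1/4}}\le C_0\epsilon_0$, where $C_0$ is a large absolute constant. By \eqref{Short} this holds for small $T$. By \eqref{Short} and subadditivity,
\[
\|a([0,T+\tau])\|_{\ell^2_{1/4}}\le CC_0\epsilon_0\le\epsilon
\]
for some $\tau>0$ independent of $T$, provided $\epsilon_0$ is small. Proposition~\ref{prop:NRG} then restores the bound $C_0\epsilon_0$. So the proposition applies on every compact interval of existence. In particular the $H^{3,0}$ norm stays bounded, and $u$ is global by Proposition~\ref{prop:LWP}. Moreover
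\begin{equation}\label{Tight}
\sum_QN_Q^{2s}\sup_t\|u_Q(t)\|_{L^2}^2\lesssim\|u_0\|_{\dot H^{s,0}}^2.
\end{equation}

For general $u_0$ satisfying \eqref{Small}, let $u^n$ be the smooth solution with data $1_{n^{-1}\le|\xi|\le n}(D)u_0$. Since $\dot H^{\frac14,0}\subset L^2_yL^4_x$, the squares $(u^n)^2$ are bounded in $L^\infty_tL^1_yL^2_x$. So for each $Q$,
\begin{equation}\label{Lip}
\sup_n\|\Lin u_Q^n\|_{L^\infty L^2}<\infty.
\end{equation}
By the Arzel\`a--Ascoli theorem, along a subsequence every $u_Q^n$ converges locally uniformly, and weakly in $L^2$ at each time. The limits define a function $u$, which inherits \eqref{Tight} and \eqref{Lip}. Thus each $u_Q$ is continuous in $L^2$, and $\sum_Qu_Q$ converges in $\dot H^{s,0}$ uniformly in time. This proves part (1) of Theorem~\ref{thm:Main}, once we know that $u$ is a solution.

To check the equation, let $Q_0$ be the cell centered at $\K_*$. The function $\la z\ra^{-5}$ belongs to $X_{Q_0}$ on any bounded interval $I$. By Lemma~\ref{lem:Transfer} and \eqref{Sum}, for $\ell\ge10$,
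\[
\sum_{d_{Q_0Q}>\ell}\|\la z\ra^{-5}u_Q^n\|_2\le C_I\,\ell^{-\frac18}
\]
uniformly in $n$. Hence $u^n\to u$ in $L^2_{\mathrm{loc}}$, and $u$ solves \eqref{CC}.

If $u_0\in H^{k,0}$ with $k\ge3$, the $u^n$ are bounded in $L^\infty(\R;H^{3,0})$. Applying Proposition~\ref{prop:LWP} on successive intervals of fixed length proves part (2).\qed

\subsection{Proof of scattering}
We first take a smooth solution as above, with $\|u_0\|_{\dot H^{-1/10,0}}\le\mathcal A$, and normalize at a positive cell $Q_0$ of original level $N_0$. In these coordinates Proposition~\ref{prop:NRG} gives
\[
\|e\|_{\ell^2_{-1/10}}+\|u\|_{L^\infty L^2}\lesssim\Lambda:=1+\mathcal AN_0^{\frac7{20}}.
\]
We will show that the profile of the function $F$ in \eqref{FEq} has bounded quadratic variation, uniformly in $T$.

For an interval $I'\subset I$ let
\[
\|F\|_{\Var(I')}=\|F\|_{L^\infty(I';L^2)}+\sup\Big(\sum_j\|S(-t_{j+1})F(t_{j+1})-S(-t_j)F(t_j)\|_{L^2}^2\Big)^{\frac12},
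\]
with the supremum over partitions of $I'$. An \emph{atom} is a function $\zeta=\sum_j1_{[t_j,t_{j+1})}S(t)\zeta_j$, where $\sum\|\zeta_j\|_{L^2}^2\le1$ and each $\hat\zeta_j$ is supported within $5\delta$ of $\K_*$. The supremum above equals $\sup_\zeta|\int_{I'}\la\Lin F,\zeta\ra\,dt|$.

Since $\nabla^2\omega(\K_*)$ is nondegenerate, linear solutions with this Fourier support satisfy the $L^4_{t,z}$ Strichartz estimate. With \eqref{Member2}, this shows that atoms are bounded multiples of test functions. By the embedding $V^2\subset U^4$ for right-continuous functions \cite[Section 2]{HHK}, it also gives
\begin{equation}\label{V4}
\|F\|_{L^4(I'\times\R^2)}\lesssim\|F\|_{\Var(I')}.
\end{equation}

\emph{Low frequency bounds.} Let $g$ be an atom or $F/\epsilon$, and let $\nu\le\delta$. Interpolating the two bounds of Lemma~\ref{lem:Transfer} and using \eqref{Sum}, we get for some $c>0$
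\begin{equation}\label{Outer}
\sup_h\|g^hM_\nu u^{\mathrm o}\|_2\lesssim\sum_Q\min\{\beta_{Q_0Q},\,\nu^{\frac12}d_{Q_0Q}^C\}\,e_Q\lesssim\nu^c.
\end{equation}
For both $p=b_\nu$ and $p=P_\nu(u^2)$ we have
\begin{equation}\label{pBound}
\nu^{-\frac12}[g,p]+\nu^{-1}\|p\|_\infty\lesssim\Lambda^2\nu^{\frac1{10}}.
\end{equation}
For $b_\nu$ this is the first inequality in \eqref{Low}. For $P_\nu(u^2)$ the sup norm is $O(\Lambda^2\nu^2)$, and for the product we use \eqref{SplitU}. Lemma~\ref{lem:Quad}(b) and Bernstein's inequality give $\|P_\nu U\|_{L^2L^\infty}\lesssim\nu^{\frac58}$. Also $|P_\nu((u^{\mathrm o})^2)|\lesssim(M_\nu u^{\mathrm o})^2\lesssim\Lambda\nu M_\nu u^{\mathrm o}$, so \eqref{Outer} applies.

\emph{The transport term.} Let $B'$ be the normal form of $(b,F)\mapsto T_bF$, and put
\[
\Xi_\nu(F)=T_{b_\nu}F-B'(\Lin b_\nu,F)=B'(b_\nu,\Lin F)-\Lin B'(b_\nu,F).
\]
By \eqref{LowHigh}, $B'(b_\nu,F)=\nu^{-1}L(b_\nu,F)$ and $B'(\Lin b_\nu,F)=L(P_\nu(u^2),F)$. We claim that for all $I'$ and all atoms $\zeta$,
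\begin{equation}\label{Xi}
\Big|\int_{I'}\la\Xi_\nu(F),\zeta\ra\,dt\Big|\lesssim\Lambda^2\min\Big\{\nu^{\frac1{10}}\big(\|F\|_{\Var(I')}+\epsilon\big),\ \nu^{-1}\Big\}.
\end{equation}

Extend $F$ and $\zeta$ by zero outside $I'$, and set
\[
F_\nu(t)=\int_0^\infty\nu e^{-\nu\theta}S(\theta)F(t-\theta)\,d\theta,\qquad\zeta_\nu(t)=\int_0^\infty\nu e^{-\nu\theta}S(-\theta)\zeta(t+\theta)\,d\theta.
\]
Then $\Lin F_\nu=\nu(F-F_\nu)$ and $\Lin\zeta_\nu=-\nu(\zeta-\zeta_\nu)$. Averaging over partitions with equal spacing $\theta$ shows that, on $I'$,
\[
\|F-F_\nu\|_2\lesssim\nu^{-\frac12}\|F\|_{\Var(I')},\qquad\|\zeta-\zeta_\nu\|_2\lesssim\nu^{-\frac12}.
\]
Since $F_\nu$ vanishes at the left end of $I'$ and $\zeta_\nu$ at the right end,
\[
\int_{I'}\la\Xi_\nu(F_\nu),\zeta_\nu\ra\,dt=\int_{I'}\la B'(b_\nu,\Lin F_\nu),\zeta_\nu\ra+\la B'(b_\nu,F_\nu),\Lin\zeta_\nu\ra\,dt.
\]
So the integral in \eqref{Xi} is a sum of terms $\iint L(p,F^\sharp,\overline{\zeta^\sharp})$. Here $p$ is as in \eqref{pBound}, $F^\sharp\in\{F,F-F_\nu\}$ and $\zeta^\sharp\in\{\zeta,\zeta-\zeta_\nu\}$, and at least one of $F^\sharp,\zeta^\sharp$ is a difference. Placing the differences in $L^2$ and using \eqref{pBound} proves the first bound.

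For the second bound we replace only $\zeta$ by $\zeta_\nu$, which is an average of atoms. Two new terms appear: a boundary term and $\int\la B'(b_\nu,\Lin F),\zeta_\nu\ra\,dt$. Both are $O(\nu^{-1})$ by \eqref{Low}, since \eqref{FEq} bounds $\Lin F$ in $L^2+\Nn$. This proves \eqref{Xi}.

\emph{Subdivision.} Let $\nu_0=c_1\Lambda^{-20}$, with $c_1>0$ a small absolute constant. Using \eqref{SplitU}, rewrite \eqref{FEq} as
\[
\Lin F=\sum_{\nu\le\nu_0}\Xi_\nu(F)+\Big(iVF+\tfrac12B'(\partial_xP_{\le\delta/2}U,F)\Big)+\Gamma,
\]
where
\[
\Gamma=\tilde G+\tfrac12B'\big(\partial_xP_{\le\delta/2}(u^{\mathrm o})^2,F\big)+\sum_{\nu_0<\nu\le\delta/2}\Xi_\nu(F).
\]
Define
\[
\Upsilon(I')=\sum_{d_{Q_0Q}\le10}\|u_Q\|_{L^4(I'\times\R^2)}^4,\qquad\Theta(I')=\sup_\zeta\Big|\int_{I'}\la\Gamma,\zeta\ra\,dt\Big|^2.
\]
Both are superadditive and continuous in $I'$. By \eqref{FEq}, \eqref{Outer} and \eqref{Xi}, $\Theta(I)\lesssim\Lambda^{44}$.

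By \eqref{LowHigh}, the symbol of $B'(\partial_x\,\cdot\,,\cdot)$ is bounded together with all its $\K_2$ derivatives. Expand it in a Fourier series in $\K_2$, and use Plancherel's theorem and \eqref{V4}. This shows that the middle term of $\Lin F$, tested against an atom on $I'$, is $O(\Upsilon(I')^{\frac12}\|F\|_{\Var(I')})$. Consequently
\[
\|F\|_{\Var(I')}\lesssim\epsilon+\Theta(I')^{\frac12}+\big(c_1^{\frac1{10}}+\Upsilon(I')^{\frac12}\big)\|F\|_{\Var(I')}.
\]
Divide $I$ into $O(\epsilon^{-2}\Lambda^{44}+\Upsilon(I))$ intervals on which $\Upsilon\le c_1$ and $\Theta\le\epsilon^2$. On each of them $\|F\|_{\Var(I')}\lesssim\epsilon$.

The difference $F-u_{Q_0}=A+Z_{Q_0}$ is $O(1)$ in $L^4_{t,z}\cap L^3L^2$, by \eqref{Lp}, \eqref{Decomp} and \eqref{Comm2}. So \eqref{V4} gives
\[
\|u_{Q_0}\|_4^4\lesssim\Lambda^{44}+\epsilon^4\sum_{d_{Q_0Q}\le10}\|u_Q\|_4^4.
\]
Multiply by $\la N_0\ra^{-16}$ and take the supremum over $Q_0$, computing each $\|u_{Q_0}\|_4$ in its own normalized coordinates. The supremum is finite, because $\|u_{Q_0}\|_4^4\lesssim N_0^2T$. So the last term can be absorbed when $\epsilon$ is small. This bounds $\Upsilon(I)$, and hence the number of intervals, independently of $T$. Thus
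\begin{equation}\label{VarBound}
\|F\|_{\Var(I)}\le C(\mathcal A,N_0).
\end{equation}

\emph{Convergence.} Let $0<\theta<1$. Suppose that there are times $t_1,\dots,t_m\ge0$ with $t_{j+1}\ge t_j+1$, such that $S(-t)u_{Q_0}(t)$ changes by more than $\theta$ in $L^2$ from each $t_j$ to the next. By the $L^3L^2$ bound, for all but $O(\theta^{-4})$ indices $j$ there is a time in $[t_j,t_j+c\theta]$ at which $\|F-u_{Q_0}\|_{L^2}\le c\theta$. The profile $S(-t)u_{Q_0}$ is Lipschitz by \eqref{Lip}. So $S(-t)F$ changes by at least $\theta/2$ between two such times with consecutive indices. By \eqref{VarBound}, $m\le C(\mathcal A,N_0,\theta)$.

Now let $u_0$ be as in Theorem~\ref{thm:Scat}. The bound on $m$ holds uniformly for the approximations $u^n$. By weak lower semicontinuity of the norm it holds for $u$ as well. Hence $S(-t)u_Q(t)$ converges in $L^2$ as $t\to+\infty$, for every $Q$. By \eqref{Tight} and dominated convergence, $S(-t)u(t)$ converges in $\dot H^{s,0}$. This proves Theorem~\ref{thm:Scat}.\qed

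\end{document}
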